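\documentclass[11pt,reqno]{amsart}

\usepackage[a4paper,margin=31mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\X}{\mathcal X}
\newcommand{\bt}{\mathbf t}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[2][]{\lVert #2\rVert_{#1}}
\newcommand{\abs}[1]{\lvert #1\rvert}

\title[Coulombic many-electron propagators]{Continuity and Sharp Spectral Barron Regularity of Coulombic Many-Electron Propagators}
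\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 35Q41, 35A08; Secondary 35B65, 81S40, 81V55}
\keywords{Coulomb Hamiltonian, propagator, dispersive estimate, spectral Barron space, Feynman path integral, Kato class}

\begin{document}

\begin{abstract}
We prove that the propagator $e^{-itH}$ of every atom and molecule has a jointly continuous integral kernel for $t\neq0$, and that
\[
\abs{K(t,x,y)}\leq Ce^{C\abs t}\abs t^{-3N/2},
\]
where $N$ is the number of electrons. This answers, for many-electron Coulomb Hamiltonians, a question that goes back to Simon's survey of Schr\"odinger semigroups. For general Kato potentials in dimension at least three, we show that the answer is negative. The Coulomb kernel is the free kernel times an amplitude of spectral Barron order $s$ for every $s<1$, and we determine the uniformly sharp region of mixed orders for its antisymmetrizations. We also prove that Feynman's time-sliced integrals converge to $K$ uniformly on $\R^{3N}\times\R^{3N}$, and that $N$-body propagators with weak short-range interactions decay from $L^1$ to $L^\infty$ at the free rate for all times.
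\end{abstract}

\maketitle

\section{Introduction}

Consider a molecule with $N\geq1$ electrons and fixed nuclei of charges $Z_1,\dots,Z_L>0$ at the points $R_1,\dots,R_L\in\R^3$. Its dynamics is generated by the self-adjoint operator
\begin{equation}\label{eq:H}
H=-\frac12\Delta+V,\qquad V(x)=-\sum_{i=1}^N\sum_{\nu=1}^L\frac{Z_\nu}{\abs{x_i-R_\nu}}+\sum_{i<j}\frac1{\abs{x_i-x_j}},
\end{equation}
on $L^2(\R^{3N})$. The kernel $K(t,x,y)$ of $e^{-itH}$ is the amplitude for passing from the configuration $y$ to the configuration $x$, and the path integral is meant to compute its values. The spectral theorem, however, defines $K$ only as a distribution. We show that it is a bounded continuous function.

The heat kernel is continuous for every potential of Kato class, which includes \eqref{eq:H} \cite[Theorem~B.7.1]{Simon}. The corresponding question for the unitary group goes back to the same survey; see also the introduction of \cite{Yajima}. The kernel of $e^{-itH}$ is smooth for smooth potentials with bounded derivatives \cite{Fujiwara,Zelditch}. It is bounded and continuous when $V$ is the Fourier transform of a finite measure, because the Dyson series then converges absolutely \cite{AHK,JSS}. The closest earlier result is due to Yajima \cite{Yajima}, who proved boundedness and continuity for a class of singular potentials containing the Coulomb potential in $\R^3$. We know of no such result for two or more interacting electrons. The dimension is a real obstacle: above dimension three, even a continuous compactly supported potential can violate the dispersive estimate \cite{GV}.

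Two related questions have a similar status. Time-sliced path integrals for \eqref{eq:H} converge strongly in $L^2$ \cite{Nelson}, with a rate on $H^2$ \cite{FWS}. Convergence of their kernels is known for smooth potentials \cite{Fujiwara} and, locally uniformly, for bounded potentials in the Sj\"ostrand class \cite{NT}. For weak short-range $N$-body interactions, asymptotic completeness \cite{IO} and Strichartz estimates \cite{Hong} are known. We have not found an $N$-body counterpart of the global $L^1$--$L^\infty$ estimate for small one-body potentials in \cite{RS}.

Our method comes from the stationary theory. Yserentant proved that Coulombic eigenfunctions have spectral Barron regularity of every order below one \cite[Theorem~4.7]{Yserentant}; see also \cite{MY25}. Ming and Yu found the sharp mixed orders \cite[Theorem~2.2]{MY}. They estimate each Coulomb term in a weighted Fourier $L^1$ norm in its own three-dimensional collision variable, lift the estimate over the other variables, and use a difference kernel for antisymmetric pairs. We show that the Dyson series of the propagator is an average of products of operators of this kind, taken at complex energies. Their scheme survives the loss of ellipticity, and the dimension $3N$ never enters the estimates.

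This paper makes three contributions.
\begin{enumerate}[label=(\roman*),leftmargin=2.2em]
\item We prove that the kernel for \eqref{eq:H} is bounded and continuous for every $N$, and find its sharp Barron regularity. A counterexample shows that the Kato condition alone does not suffice.
\item We prove that the time-sliced kernels for \eqref{eq:H} converge uniformly in both endpoints, collision configurations included.
\item We extend the kernel bound to a general class of many-body potentials. For weak short-range interactions it holds globally in time.
\end{enumerate}
We use several classical devices. The substitution in Section~\ref{sec:kernel} is the pseudo-conformal transformation, and writing time-ordered integrals as products of resolvents is standard. The determinant bound in Section~\ref{sec:multi} is a form of local nondeterminism for the Brownian bridge \cite{Berman}. Bounds on Dyson terms by Gaussian determinants appear, for one particle, in \cite{KS,Yajima}. The category argument for the counterexample is in the spirit of \cite{GV}.

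Section~\ref{sec:setting} states the results. Section~\ref{sec:operators} estimates the Coulomb operators, and Section~\ref{sec:kernel} deduces the kernel theorems. Section~\ref{sec:multi} treats general potentials, and Section~\ref{sec:slicing} treats time slicing. Sharpness is proved in Section~\ref{sec:sharp}, and Section~\ref{sec:conclusion} lists remaining questions. Two approximation lemmas are placed in Appendix~\ref{app}.

\section{Setting and main results}\label{sec:setting}

Put $D=3N$, $H_0=-\frac12\Delta$, $U_0(t)=e^{-itH_0}$ and $\langle\xi\rangle=(1+\abs\xi^2)^{1/2}$. Negative times follow by complex conjugation, so we take $t>0$. A bounded function $K$ is the \emph{kernel} of an operator $U$ if $Uf=\int K(\cdot,y)f(y)\dd y$ for all $f\in L^1\cap L^2$. The kernel of $U_0(t)$ is
\[
K_0(t,x,y)=(2\pi it)^{-D/2}e^{i\abs{x-y}^2/2t}.
\]
We write the potential in \eqref{eq:H} as
\begin{equation}\label{eq:V}
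V(x)=\sum_\ell\frac{c_\ell}{\abs{P_\ell x-r_\ell}},\qquad Q=\sum_\ell\abs{c_\ell}.
\end{equation}
Here $P_\ell$ is the orthogonal projection onto a three-dimensional subspace $E_\ell\subset\R^D$, and $r_\ell\in E_\ell$. For a nuclear term, $E_\ell$ is the space of the $i$th electron, $c_\ell=-Z_\nu$ and $r_\ell=R_\nu$. For a pair term, $E_\ell=\{x\mid x_i=-x_j,\ x_k=0\text{ for }k\neq i,j\}$, $c_\ell=2^{-1/2}$ and $r_\ell=0$.

\begin{definition}[Spectral Barron space]
For a continuous weight $w\geq1$, the space $\B_w$ consists of the functions $f(x)=\int e^{ix\cdot\xi}\dd\mu(\xi)$, with $\mu$ a complex measure, for which
\[
\norm[\B_w]{f}\coloneqq\int w\dd\abs\mu<\infty.
\]
We write $\B^s$ when $w=\langle\xi\rangle^s$, and $\B=\B^0$.
\end{definition}

Measures are admitted because a function of one collision variable has a singular Fourier transform. The space $\B$ is a Banach algebra. For $0<s<1$, functions in $\B^s$ are bounded and H\"older continuous of order $s$.

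\begin{theorem}[The Coulomb kernel]\label{thm:main}
Let $H$ be given by \eqref{eq:H}. There is a continuous function $A$ on $(0,\infty)\times\R^D\times\R^D$, symmetric in $x$ and $y$, such that $e^{-itH}$ has the kernel
\[
K(t,x,y)=K_0(t,x,y)A(t,x,y).
\]
With an absolute constant $C_0$,
\begin{equation}\label{eq:sup}
\abs{A(t,x,y)-1}\leq C_0Q\,t^{1/2}e^{C_0Q^2t}.
\end{equation}
For every $0\leq s<1$ there is $C=C(s,Q)$ such that
\begin{equation}\label{eq:iso}
\sup_y\norm[\B^s]{A(t,\cdot,y)-1}\leq Ct^{(1-s)/2}e^{Ct}.
\end{equation}
\end{theorem}

The proof uses only the form \eqref{eq:V}. After rescaling the coordinates, it therefore covers arbitrary masses and charges, including quantum nuclei.

For a nonempty set $I\subseteq\{1,\dots,N\}$ and $s,\alpha,\beta\geq0$, the mixed weight of \cite{MY} and its critical exponent are
\begin{equation}\label{eq:weight}
w(\xi)=\langle\xi\rangle^s\prod_{i\in I}\langle\xi_i\rangle^\alpha\prod_{j\notin I}\langle\xi_j\rangle^\beta,\qquad
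\theta=\begin{cases}s+\alpha,&I^c=\varnothing,\\ s+\alpha+\beta,&\abs{I^c}=1,\\ s+\max\{\alpha+\beta,2\beta\},&\abs{I^c}\geq2.\end{cases}
\end{equation}
Let $\mathfrak S_I$ be the permutation group of $I$. On functions antisymmetric under $\mathfrak S_I$, the propagator acts by the kernel
\[
K_I(t,x,y)=\frac1{\abs I!}\sum_{\pi\in\mathfrak S_I}\operatorname{sgn}(\pi)K(t,x,\pi y).
\]

\begin{theorem}[Pauli refinement]\label{thm:pauli}
If $\theta<1$ in \eqref{eq:weight}, then there is $C=C(\theta,Q)$ such that
\[
\bigl\|e^{-i\abs{\,\cdot\,}^2/2t}K_I(t,\cdot,y)\bigr\|_{\B_w}\leq Ce^{Ct}t^{-D/2}w(y/t)\qquad(t>0,\ y\in\R^D).
\]
\end{theorem}

\begin{corollary}[Dispersion and smoothing]\label{cor:disp}
For $1\leq p\leq2$,
\[
\norm[L^p\to L^{p'}]{e^{-itH}}\leq\bigl(Ce^{Ct}t^{-3N/2}\bigr)^{2/p-1}.
\]
If $\theta<1$, $f\in L^2$ is antisymmetric under $\mathfrak S_I$, and $wf\in L^1$, then $\chi e^{-itH}f\in\B_w$ for all $t>0$ and $\chi\in C_c^\infty(\R^D)$.
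\end{corollary}

\subsection{Convergence of the path integral}

For $n\geq1$, put $\tau=t/n$ and
\[
U_n(t)=U_0(\tau)\bigl(e^{-i\tau V}U_0(\tau)\bigr)^{n-1}.
\]
Written out, its kernel is Feynman's oscillatory integral over polygonal paths from $z_0=y$ to $z_n=x$:
\[
(2\pi i\tau)^{-nD/2}\int\exp\Bigl(i\sum_{j=1}^n\frac{\abs{z_j-z_{j-1}}^2}{2\tau}-i\tau\sum_{j=1}^{n-1}V(z_j)\Bigr)\dd z_1\cdots\dd z_{n-1}.
\]

\begin{theorem}[Time slicing]\label{thm:slicing}
Let $H$ be given by \eqref{eq:H} and let $t>0$. Each $U_n(t)$ has a bounded continuous kernel $K_n$, and
\[
\lim_{n\to\infty}\ \sup_{x,y\in\R^D}\abs{K_n(t,x,y)-K(t,x,y)}=0.
\]
\end{theorem}

The Lie--Trotter product $(U_0(\tau)e^{-i\tau V})^n$ has the kernel $K_n(t,x,y)e^{-i\tau V(y)}$. It therefore converges uniformly as long as $y$ stays at a positive distance from the collision set.

\subsection{General many-body potentials}

In this subsection $D\geq1$ is arbitrary.

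\begin{definition}[Collision norms]\label{def:X}
Let $\X$ be the space of finite sums $F=\sum_ab_a\cdot(f_a\circ P_a)$. Here $b_a\in\B(\R^D)$, $P_a$ is the orthogonal projection onto any subspace $E_a$ of dimension $d_a\geq0$, and $f_a\in L^1(E_a)$; for $d_a=0$, $f_a$ is a constant. For $\sigma>0$ and $\lambda\geq0$, set
\[
\norm[\sigma]{F}=\inf\sum_a\norm[\B]{b_a}(\pi\sigma)^{-d_a/2}\norm[L^1]{f_a},\qquad
\kappa_\lambda(F)=\int_0^\infty e^{-\lambda\sigma}\norm[\sigma]{F}\dd\sigma,
\]
where the infimum runs over all representations of $F$.
\end{definition}

The function $\sigma\mapsto\norm[\sigma]F$ is nonincreasing. If it is integrable near $0$, then $\kappa_\lambda(F)\to0$ as $\lambda\to\infty$. By Lemma~\ref{lem:power}, this holds for sums of terms $\abs{Px-r}^{-\gamma}$ with $0<\gamma<\min\{2,\operatorname{rank}P\}$. These are all the power singularities in the Kato class.

\begin{theorem}[General kernel bound]\label{thm:general}
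Let $V\in\X$ be real with $\int_0^1\norm[\sigma]V\dd\sigma<\infty$, and let $H=H_0+V$ be the form sum. Then $e^{-itH}$ has the kernel $K_0A$ with $A$ continuous in $(t,x,y)$. For every $\lambda\geq0$ with $\kappa_\lambda(V)<1$,
\[
\abs{A(t,x,y)}\leq e^{\lambda t}\bigl(1-\kappa_\lambda(V)\bigr)^{-2}.
\]
\end{theorem}

\begin{corollary}[Global decay at weak coupling]\label{cor:global}
Let $d\geq3$ and $V=\sum_{i<j}v_{ij}(x_i-x_j)$ on $\R^{dN}$, with real $v_{ij}\in\B\cap L^1(\R^d)$. If
\[
\kappa\coloneqq\frac d{2\pi(d-2)}\sum_{i<j}\norm[\B]{v_{ij}}^{1-2/d}\norm[L^1]{v_{ij}}^{2/d}<1,
\]
then $\norm[L^1\to L^\infty]{e^{-itH}}\leq(1-\kappa)^{-2}(2\pi t)^{-dN/2}$ for all $t>0$. The same bound, with $d=3$ and $\kappa=1/2$, holds for \eqref{eq:H} with each $\abs r^{-1}$ replaced by $e^{-\mu\abs r}/\abs r$, provided that $\mu/Q$ exceeds an absolute constant.
\end{corollary}

\subsection{Sharpness of the main results}

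The first proposition shows that the exponents in Theorems~\ref{thm:main} and~\ref{thm:pauli} cannot be improved uniformly over the Hamiltonians \eqref{eq:H}. The second answers the continuity question for the full Kato class, which contains all bounded potentials.

\begin{proposition}[Atomic tests]\label{prop:atoms}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item For one electron and a nucleus of charge $Z$ at the origin,
\[
A(t,0,0)=1+Z\sqrt{2\pi it}+O(t)\qquad(t\downarrow0).
\]
\item Let $H$ describe neutral hydrogen, helium or lithium, and let $I=\{1\}$. If $\theta\geq1$, there is no $t>0$ for which $\norm[\B_w]{e^{-i\abs{\,\cdot\,}^2/2t}K(t,\cdot,y)}$ is bounded by a polynomial in $\abs y$. In particular, \eqref{eq:iso} fails for $s=1$.
\end{enumerate}
\end{proposition}

\begin{proposition}[Failure in the Kato class]\label{prop:kato}
For every $D\geq3$ there is a real continuous potential $V$ on $\R^D$, vanishing at infinity, such that the distribution kernel of $e^{-i(H_0+V)}$ is not a bounded function on any neighborhood of $(0,0)$.
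\end{proposition}

\section{Weighted Coulomb operators at complex energy}\label{sec:operators}

A Coulomb term convolves with $\abs q^{-2}$ along $E_\ell$ in Fourier space. In the stationary problem, it is followed by a resolvent below the spectrum. Here the resolvent may be large on an arbitrary sphere, so the estimates must be uniform in the center and radius of that sphere. We first prove the scalar bound and lift it to $\R^D$, and then treat antisymmetric pairs.

Fix $t,\lambda>0$. For a finite complex measure $\mu$ on $\R^D\times\R$, define $T_\lambda\mu$ by
\begin{equation}\label{eq:T}
\int\varphi\dd(T_\lambda\mu)=\frac{-it}{2\pi^2}\sum_\ell c_\ell\int\!\!\int_{E_\ell}
\frac{e^{-iq\cdot r_\ell}\,\varphi(\xi+q,\omega+q\cdot r_\ell)}{\lambda+i\bigl(\frac t2\abs{\xi+q}^2+\omega+q\cdot r_\ell\bigr)}\frac{\dd q}{\abs q^2}\dd\mu(\xi,\omega)
\end{equation}
for bounded Borel functions $\varphi$. Write $\norm[w]\mu=\int w(\xi)\dd\abs\mu(\xi,\omega)$.

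\subsection{Scalar and ordinary estimates}

\begin{lemma}[Scalar estimate]\label{lem:scalar}
For $0\leq\theta<1$, uniformly in $\eta\in\R^3$ and $\omega\in\R$,
\[
t\int_{\R^3}\frac{\abs q^{\theta-2}\dd q}{\abs{\lambda+i(\frac t2\abs{q+\eta}^2+\omega)}}\leq C_\theta\Bigl(\frac t\lambda\Bigr)^{(1-\theta)/2}.
\]
\end{lemma}

\begin{proof}
After scaling $q$ by $(2\lambda/t)^{1/2}$, it suffices to bound $\int\abs q^{\theta-2}\langle\abs{q+\eta}^2+\omega\rangle^{-1}\dd q$. The ball $\abs q\leq1$ contributes at most $4\pi$. Outside it, $\abs q^{\theta-2}\leq\abs q^{\vartheta-2}$ with $\vartheta=(1+\theta)/2\in(0,1)$. For $\eta\neq0$,
\[
\int_{\mathbb S^2}\abs{\rho e-\eta}^{\vartheta-2}\dd e=\frac{2\pi}{\vartheta\rho\abs\eta}\Bigl((\rho+\abs\eta)^\vartheta-\bigl|\rho-\abs\eta\bigr|^\vartheta\Bigr)\leq C\rho^{\vartheta-2},
\]
because $((1+a)^\vartheta-\abs{1-a}^\vartheta)/a$ is bounded for $a>0$. The bound also holds for $\eta=0$. Polar coordinates about $-\eta$ and the substitution $v=\rho^2$ now bound the exterior integral by
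\[
C\int_0^\infty v^{(\vartheta-1)/2}\langle v+\omega\rangle^{-1}\dd v.
\]
The part $v\leq1$ is bounded. On $v\geq1$, apply H\"older's inequality with a finite exponent $p>2/(1-\vartheta)$, and note that $\langle\cdot\rangle^{-1}\in L^{p'}(\R)$.
\end{proof}

With a sufficiently large constant $C'_\theta$ depending only on $\theta$, set
\[
g_\theta(\lambda)=C'_\theta Q\bigl((t/\lambda)^{1/2}+(t/\lambda)^{(1-\theta)/2}\bigr).
\]

\begin{proposition}[Fiberwise estimate]\label{prop:ordinary}
Let $0\leq\theta<1$, and suppose that a weight $w$ satisfies
\begin{equation}\label{eq:ratio}
w(\xi+q)\leq(1+\abs q)^\theta w(\xi)\qquad(\xi\in\R^D,\ q\in E_\ell)
\end{equation}
for every $\ell$. Then $\norm[w]{T_\lambda\mu}\leq g_\theta(\lambda)\norm[w]\mu$. The same bound holds when every factor in \eqref{eq:T} is replaced by its modulus.
\end{proposition}

\begin{proof}
Fix $\ell$, $\xi$ and $\omega$. For $q\in E_\ell$,
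\[
\tfrac t2\abs{\xi+q}^2+\omega+q\cdot r_\ell=\tfrac t2\abs{q+P_\ell\xi+r_\ell/t}^2+\omega',
\]
where $\omega'$ is independent of $q$. Use $(1+\abs q)^\theta\leq1+\abs q^\theta$ and apply Lemma~\ref{lem:scalar} with the exponents $0$ and $\theta$. Then integrate against $w\dd\abs\mu$ and sum over $\ell$.
\end{proof}

\subsection{The antisymmetric gain}

For a pair inside $I$, the weight \eqref{eq:weight} satisfies \eqref{eq:ratio} only with the exponent $s+2\alpha$. The difference kernel of \cite[Proposition~3.3]{MY} lowers this to $s+\alpha$. Permutations act on measures through the variable $\xi$.

\begin{proposition}[Antisymmetric estimate]\label{prop:anti}
Let $w$ and $\theta<1$ be as in \eqref{eq:weight}. If $\mu$ is antisymmetric under $\mathfrak S_I$, then so is $T_\lambda\mu$, and $\norm[w]{T_\lambda\mu}\leq g_\theta(\lambda)\norm[w]\mu$.
\end{proposition}

\begin{proof}
A permutation of the electrons permutes the terms of \eqref{eq:T}, so it commutes with $T_\lambda$. Since $\langle z+z'\rangle\leq\langle z\rangle+\abs{z'}$, condition \eqref{eq:ratio} holds for the nuclear terms and for the pairs not contained in $I$. These terms are estimated as in Proposition~\ref{prop:ordinary}.

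Let $\ell$ correspond to $i,j\in I$, so that $r_\ell=0$, and put $d=2P_\ell\xi$. Exchanging $\xi_i$ and $\xi_j$ maps $\xi$ to $\xi-d$. The involution $(\xi,q)\mapsto(\xi-d,q+d)$ preserves $\xi+q$, reverses the sign of $\dd q\dd\mu$, and exchanges $\abs q$ with $\abs{q+d}$. It maps the region $\abs q>\abs{q+d}$ onto the region $\abs q<\abs{q+d}$, and it shows that the set where they are equal contributes nothing. Thus $\abs q^{-2}$ in \eqref{eq:T} may be replaced by
\[
\Bigl(\frac1{\abs q^2}-\frac1{\abs{q+d}^2}\Bigr)_+\leq\frac1{\abs q^2}\,\frac{2\abs d}{\abs q+\abs d}.
\]
Suppose, by symmetry, that $\abs{\xi_i}\geq\abs{\xi_j}$. Then $\abs d=\sqrt2\abs{\xi_i-\xi_j}\leq3\abs{\xi_i}$. Since $\alpha<1$, we obtain for $d\neq0$
\[
\frac{w(\xi+q)}{w(\xi)}\leq(1+\abs q)^{s+\alpha}\Bigl(1+\frac{3\abs q}{\abs d}\Bigr)^\alpha\leq3(1+\abs q)^\theta\,\frac{\abs q+\abs d}{\abs d}.
\]
The product of the last two bounds is $6\abs q^{-2}(1+\abs q)^\theta$, and Lemma~\ref{lem:scalar} applies as before.
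\end{proof}

\section{Proof of the kernel theorems}\label{sec:kernel}

We expand the propagator of a regularized potential in a Dyson series. A change of variables turns each term into an average of products of the operators $T_\lambda$. The bounds of Section~\ref{sec:operators} then allow us to remove the regularization and sum the series.

Let $\Delta_m=\{\bt\in\R^m\mid0<t_1<\dots<t_m<t\}$, and put $t_0=0$ and $t_{m+1}=t$. With $h_a=\mathbf1_{(0,a)}-a/t\in L^2(0,t)$, define a quadratic form on $(\R^D)^m$ by
\begin{equation}\label{eq:G}
\G_\bt(k)=\Bigl\|\sum_jh_{t_j}k_j\Bigr\|_{L^2(0,t)}^2=\sum_{j,l}\frac{\min\{t_j,t_l\}\,(t-\max\{t_j,t_l\})}t\,k_j\cdot k_l.
\end{equation}
For tempered distributions $F_1,\dots,F_m$ on $\R^D$, put
\[
\Phi_\bt[F_1,\dots,F_m]=e^{-\frac i2\G_\bt(-i\nabla)}(F_1\otimes\dots\otimes F_m).
\]
Finally, let $\gamma(a)=y+\frac at(x-y)$ and $\gamma(\bt)=(\gamma(t_1),\dots,\gamma(t_m))$.

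\begin{lemma}[Dyson terms]\label{lem:dyson}
If $F_1,\dots,F_m\in\B$, then the operator
\begin{equation}\label{eq:product}
U_0(t-t_m)F_mU_0(t_m-t_{m-1})\cdots F_1U_0(t_1)
\end{equation}
has the kernel $K_0(t,x,y)\,\Phi_\bt[F_1,\dots,F_m](\gamma(\bt))$.
\end{lemma}

\begin{proof}
By superposition, it suffices to take $F_j=e^{ik_j\cdot x}$. Put $k(a)=\sum_{t_j<a}k_j$, and let $\bar k=\sum_j(1-t_j/t)k_j$ be its mean on $(0,t)$. The operator maps $e^{i\xi\cdot x}$ to
\[
\exp\Bigl(i(\xi+k(t))\cdot x-\frac i2\int_0^t\abs{\xi+k(a)}^2\dd a\Bigr).
\]
Since $k-\bar k=-\sum_jh_{t_j}k_j$, the integral equals $t\abs{\xi+\bar k}^2+\G_\bt(k_1,\dots,k_m)$. Fourier inversion in the variable $\xi+\bar k$ gives the kernel $K_0\exp\bigl(i\sum_jk_j\cdot\gamma(t_j)-\frac i2\G_\bt\bigr)$.
\end{proof}

Let $\eta_\eps$ be the Poisson kernel on $\R^D$, with Fourier multiplier $e^{-\eps\abs k}$, and put $V^\eps=V*\eta_\eps$. For \eqref{eq:V},
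\[
V^\eps(x)=\sum_\ell\frac{c_\ell}{2\pi^2}\int_{E_\ell}e^{ik\cdot(x-r_\ell)}e^{-\eps\abs k}\frac{\dd k}{\abs k^2},
\]
so $V^\eps\in\B$. By Lemma~\ref{lem:dyson}, $e^{-it(H_0+V^\eps)}$ has the continuous kernel $K_0A^\eps$, where
\begin{equation}\label{eq:dyson}
A^\eps=1+\sum_{m\geq1}A_m^\eps,\qquad A_m^\eps=(-i)^m\int_{\Delta_m}\Phi_\bt[V^\eps,\dots,V^\eps](\gamma(\bt))\dd\bt.
\end{equation}

\begin{proposition}[Resolvent representation]\label{prop:rep}
Let $\mu_y$ be the unit mass at the point $(-y/t,-\abs y^2/2t)$. As $\eps\downarrow0$, $A_m^\eps$ converges pointwise to the function $A_m$ given by
\begin{equation}\label{eq:rep}
e^{-ix\cdot y/t}A_m(t,x,y)=\int_{0<\lambda_1<\dots<\lambda_m}e^{-\lambda_m}\int e^{ix\cdot\xi}\dd(T_{\lambda_m}\cdots T_{\lambda_1}\mu_y)\dd\lambda_1\cdots\dd\lambda_m.
\end{equation}
Moreover, $\abs{A_m^\eps}\leq\int_{0<\lambda_1<\dots<\lambda_m}e^{-\lambda_m}\prod_jg_0(\lambda_j)\dd\lambda_j$.
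\end{proposition}

\begin{proof}
Expand $A_m^\eps$ over $\ell_1,\dots,\ell_m$ and the frequencies $k_j\in E_{\ell_j}$. The resulting integrals converge absolutely. Substitute
\[
t_j=\frac t{1+u_j},\qquad k_j=(1+u_j)q_j,\qquad u_1>\dots>u_m>u_{m+1}=0.
\]
The measure $\abs{k_j}^{-2}\dd k_j\dd t_j$ becomes $t(1+u_j)^{-1}\abs{q_j}^{-2}\dd q_j\dd u_j$. Furthermore,
\[
k_j\cdot\gamma(t_j)=q_j\cdot x+u_jq_j\cdot y,\qquad\G_\bt(k)=t\sum_j(u_j-u_{j+1})\abs{q_1+\dots+q_j}^2.
\]
Put $(p_0,\omega_0)=(-y/t,-\abs y^2/2t)$, $p_j=p_{j-1}+q_j$ and $\omega_j=\omega_{j-1}+q_j\cdot r_{\ell_j}$. The total phase is then
\[
\sum_jk_j\cdot(\gamma(t_j)-r_{\ell_j})-\tfrac12\G_\bt(k)=\sum_jq_j\cdot(x-r_{\ell_j})-\sum_j(u_j-u_{j+1})\bigl(\tfrac t2\abs{p_j}^2+\omega_j\bigr).
\]
Next insert
\[
\frac{e^{-\eps(1+u_j)\abs{q_j}}}{1+u_j}=\int_{\eps\abs{q_j}}^\infty e^{-\nu_j(1+u_j)}\dd\nu_j,
\]
which preserves absolute convergence by Tonelli's theorem. With $\lambda_j=\nu_1+\dots+\nu_j$ and $\lambda_0=0$, one has
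\[
\sum_j\nu_j(1+u_j)=\lambda_m+\sum_j(u_j-u_{j+1})\lambda_j.
\]
Integrating each difference $u_j-u_{j+1}$ over $(0,\infty)$, we find
\[
e^{-ix\cdot y/t}A_m^\eps=\Bigl(\frac{-it}{2\pi^2}\Bigr)^m\sum_{\ell_1,\dots,\ell_m}\int e^{-\lambda_m}e^{ix\cdot p_m}\prod_{j=1}^m\frac{c_{\ell_j}e^{-iq_j\cdot r_{\ell_j}}\mathbf1_{\{\lambda_j-\lambda_{j-1}>\eps\abs{q_j}\}}}{\lambda_j+i(\frac t2\abs{p_j}^2+\omega_j)}\frac{\dd q_j\dd\lambda_j}{\abs{q_j}^2}.
\]
Take moduli and integrate in $q_m,\dots,q_1$, in this order, using Proposition~\ref{prop:ordinary} with $w=1$. This gives the stated bound, which is finite by \eqref{eq:sum} below. Dominated convergence as $\eps\downarrow0$ gives \eqref{eq:rep}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:pauli}]
Put $\Gamma_\theta(\lambda)=\int_0^\lambda g_\theta$. Writing $e^{-\lambda_m}=\int_{\lambda_m}^\infty e^{-\lambda}\dd\lambda$ gives
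\begin{equation}\label{eq:sum}
\int_{0<\lambda_1<\dots<\lambda_m}e^{-\lambda_m}\prod_jg_\theta(\lambda_j)\dd\lambda_j=\int_0^\infty e^{-\lambda}\frac{\Gamma_\theta(\lambda)^m}{m!}\dd\lambda.
\end{equation}
Since $\theta<1$, Young's inequality yields
\[
\Gamma_\theta(\lambda)\leq CQ\bigl(t^{1/2}\lambda^{1/2}+t^{(1-\theta)/2}\lambda^{(1+\theta)/2}\bigr)\leq\lambda/2+C't.
\]
The sum of \eqref{eq:sum} over $m\geq1$ is therefore at most
\begin{equation}\label{eq:total}
\int_0^\infty e^{-\lambda}\Gamma_\theta(\lambda)e^{\Gamma_\theta(\lambda)}\dd\lambda\leq Ct^{(1-\theta)/2}e^{Ct}.
\end{equation}
For $\theta=0$, the same computation gives $C_0Qt^{1/2}e^{C_0Q^2t}$.

It follows that $A^\eps\to A\coloneqq1+\sum_mA_m$ pointwise and boundedly for each $t$, and that \eqref{eq:sup} holds. By Hardy's inequality and Lemma~\ref{lem:reg}, $e^{-it(H_0+V^\eps)}\to e^{-itH}$ strongly. Hence $K_0A$ is the kernel of $e^{-itH}$. The operators $H_0+V^\eps$ are real and self-adjoint, so $A^\eps$ and $A$ are symmetric in $x$ and $y$.

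The weight $w(\xi)=\langle\xi+y/t\rangle^s$ satisfies \eqref{eq:ratio} with $\theta=s$, and $\norm[w]{\mu_y}=1$. Proposition~\ref{prop:ordinary} and \eqref{eq:rep}--\eqref{eq:total} give \eqref{eq:iso}. By \eqref{eq:iso} with $s=1/2$ and symmetry, the functions $A(t,\cdot,\cdot)$ are bounded and equicontinuous for $t$ in a compact subset of $(0,\infty)$. If $t_n\to t>0$, strong continuity of the group identifies every locally uniform limit point of $A(t_n,\cdot,\cdot)$ with $A(t,\cdot,\cdot)$. The Arzel\`a--Ascoli theorem gives joint continuity, and Theorem~\ref{thm:main} follows.

For Theorem~\ref{thm:pauli}, note that
\[
e^{-i\abs x^2/2t}K_I(t,x,y)=\frac{e^{i\abs y^2/2t}}{(2\pi it)^{D/2}\abs I!}\sum_\pi\operatorname{sgn}(\pi)e^{-ix\cdot\pi y/t}A(t,x,\pi y).
\]
The antisymmetrized sum is represented by \eqref{eq:rep} with $\mu_y$ replaced by $\frac1{\abs I!}\sum_\pi\operatorname{sgn}(\pi)\mu_{\pi y}$. This measure is antisymmetric and has norm at most $w(y/t)$. Apply Proposition~\ref{prop:anti} and \eqref{eq:total}.
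\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:disp}]
The first assertion follows by interpolation with unitarity. For the second, integrate the bound of Theorem~\ref{thm:pauli} against $\abs{f(y)}$. This shows that $e^{-i\abs x^2/2t}e^{-itH}f\in\B_w$. Since $w(\xi+q)\leq w(\xi)(1+\abs q)^{C}$, multiplication by the test function $\chi e^{i\abs x^2/2t}$ preserves $\B_w$.
\end{proof}

\section{A multilinear dispersive estimate}\label{sec:multi}

The substitution above relies on the homogeneity of the potential and on continuous time. For general potentials and for time slicing, we estimate \eqref{eq:product} at fixed times. The Barron factors are treated as spectators, while the integrable factors disperse in their collision variables. A determinant bound shows that this dispersion persists however the collision subspaces are arranged.

For $\bt\in\Delta_m$, let $J_p$ be the first of the longest among the intervals $J_r=(t_r,t_{r+1})$, $0\leq r\leq m$. Assign the other intervals to the times $t_j$ by
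\[
J_j^*=\begin{cases}J_{j-1},&j\leq p,\\ J_j,&j>p,\end{cases}\qquad\sigma_j=\abs{J_j^*}.
\]

\begin{lemma}[Determinant bound]\label{lem:det}
For any subspaces $E_1,\dots,E_m$ of $\R^D$, the restriction of $\G_\bt$ to $\mathbf E=E_1\oplus\dots\oplus E_m$ has determinant at least $\prod_j(\sigma_j/2)^{\dim E_j}$.
\end{lemma}

\begin{proof}
Choose an orthonormal basis $(e_{j,a})_a$ of each $E_j$. By \eqref{eq:G}, the determinant is the Gram determinant of the vectors $h_{t_j}e_{j,a}$ in $L^2(0,t;\R^D)$. Order them first by $j$, in the order $1,\dots,p,m,m-1,\dots,p+1$, and then by $a$.

The function $\phi_j=\sigma_j^{-1}\mathbf1_{J_j^*}-\abs{J_p}^{-1}\mathbf1_{J_p}$ has mean zero, so $\langle h_{t_l},\phi_j\rangle=\int_0^{t_l}\phi_j$. This is $0$ if $l$ precedes $j$, and it is $\pm1$ if $l=j$. Hence $\phi_je_{j,a}$ is orthogonal to all predecessors of $h_{t_j}e_{j,a}$ and has inner product $\pm1$ with that vector. Its squared norm is $\sigma_j^{-1}+\abs{J_p}^{-1}\leq2/\sigma_j$. The squared distance from $h_{t_j}e_{j,a}$ to the span of its predecessors is therefore at least $\sigma_j/2$. The Gram determinant is the product of these squared distances.
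\end{proof}

\begin{proposition}[Multilinear estimate]\label{prop:multi}
For $F_1,\dots,F_m\in\X$, the distribution $\Phi_\bt[F_1,\dots,F_m]$ is a function of $z\in(\R^D)^m$. It is jointly continuous in $(t,\bt,z)$, and
\begin{equation}\label{eq:multi}
\norm[L^\infty]{\Phi_\bt[F_1,\dots,F_m]}\leq\prod_{j=1}^m\norm[\sigma_j]{F_j}.
\end{equation}
Lemma~\ref{lem:dyson} remains valid if each $F_j$ has a representation in which all $f_a$ are bounded.
\end{proposition}

\begin{proof}
By multilinearity, we may take $F_j=b_j\cdot(f_j\circ P_j)$ with $b_j=\int e^{ik_j\cdot x}\dd\mu_j(k_j)$. Suppose first that the $f_j$ are Schwartz functions, and write $f=\bigotimes_jf_j=\int_{\mathbf E}e^{iq\cdot z}\check f(q)\dd q$. Then
\[
\Phi_\bt(z)=\int\Bigl(\int_{\mathbf E}e^{i(k+q)\cdot z-\frac i2\G_\bt(k+q)}\check f(q)\dd q\Bigr)\prod_j\dd\mu_j(k_j),
\]
which is jointly continuous. For fixed $k$, the phase is $-\frac12\G_\bt(q)$ plus a real affine function of $q$. Up to a unimodular factor, the inner integral is thus a value of $e^{-\frac i2\G_\bt|_{\mathbf E}(-i\nabla)}f$. The convolution kernel of this multiplier has the constant modulus
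\[
(2\pi)^{-\dim\mathbf E/2}(\det\G_\bt|_{\mathbf E})^{-1/2}\leq\prod_j(\pi\sigma_j)^{-\dim E_j/2},
\]
by Lemma~\ref{lem:det}. Consequently
\[
\abs{\Phi_\bt(z)}\leq\prod_j\norm[\B]{b_j}(\pi\sigma_j)^{-\dim E_j/2}\norm[L^1]{f_j}.
\]

General $f_j$ are $L^1$ limits of Schwartz functions. The corresponding $\Phi_\bt$ converge as distributions. By the last bound, they also converge uniformly in $z$ and locally uniformly in $(t,\bt)$. This proves continuity, and taking infima over representations gives \eqref{eq:multi}. If the $f_j$ are bounded, choose approximations that also converge boundedly almost everywhere. The approximating $F_j$ belong to $\B$, and the operators \eqref{eq:product} converge strongly. The kernel identity passes to the limit.
\end{proof}

\begin{lemma}[Time integration]\label{lem:time}
For nonnegative nonincreasing functions $\psi_1,\dots,\psi_m$ and $\lambda\geq0$,
\[
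\int_{\Delta_m}\prod_j\psi_j(\sigma_j)\dd\bt\leq(m+1)e^{\lambda t}\prod_j\int_0^\infty e^{-\lambda\sigma}\psi_j(\sigma)\dd\sigma.
\]
For $\tau=t/n$, the same bound holds for $\tau^m\sum_{\bt\in\Delta_m\cap(\tau\mathbb Z)^m}\prod_j\psi_j(\sigma_j)$.
\end{lemma}

\begin{proof}
There are $m+1$ possible values of $p$. For each of them, the map $\bt\mapsto(\sigma_j)_j$ is injective and preserves volume. Since $\sum_j\sigma_j\leq t$, we may insert the factor $e^{\lambda t}\prod_je^{-\lambda\sigma_j}\geq1$ and integrate over $(0,\infty)^m$. In the discrete case each $\sigma_j$ is a positive multiple of $\tau$, and monotonicity bounds the sums by the integrals.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The bound $e^{-\sigma H_0}\abs{f_a\circ P_a}\leq(2\pi\sigma)^{-d_a/2}\norm[L^1]{f_a}$ gives $e^{-\sigma H_0}\abs V\leq\norm[\sigma]V$. Hence $(H_0+\lambda)^{-1}\abs V\leq\kappa_\lambda(V)$ pointwise for $\lambda>0$. The Schur test for $\abs V^{1/2}(H_0+\lambda)^{-1}\abs V^{1/2}$ yields the form bound $\abs V\leq\kappa_\lambda(V)(H_0+\lambda)$. Thus $H$ is defined, and Lemma~\ref{lem:reg} applies.

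The function $V^\eps=V*\eta_\eps$ belongs to $\B$, because each $f_a$ has a bounded Fourier transform and $\sup_k\int_{E_a}e^{-\eps\abs{k+q}}\dd q<\infty$. So \eqref{eq:dyson} holds. Fourier multipliers commute with translations, whence
\[
\Phi_\bt[V^\eps,\dots,V^\eps]=\Phi_\bt[V,\dots,V]*\eta_\eps^{\otimes m}.
\]
These functions are bounded by $\prod_j\norm[\sigma_j]V$ and converge pointwise as $\eps\downarrow0$. By Lemma~\ref{lem:time} and dominated convergence, $e^{-itH}$ has the kernel $K_0A$ with
\begin{equation}\label{eq:series}
A=1+\sum_{m\geq1}(-i)^m\int_{\Delta_m}\Phi_\bt[V,\dots,V](\gamma(\bt))\dd\bt.
\end{equation}
The $m$th term is at most $(m+1)e^{\lambda t}\kappa_\lambda(V)^m$, and summation gives the stated bound. Each term is continuous in $(t,x,y)$: rescale $\Delta_m$ to $t=1$, and use the monotonicity of $\norm[\sigma]V$ to obtain a locally uniform majorant. The series converges locally uniformly, so $A$ is continuous.
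\end{proof}

\begin{lemma}[Gaussian superpositions]\label{lem:power}
Let $P$ be an orthogonal projection of rank $d$, let $r$ lie in its range, and let $0<\gamma<d$. If $\abs\phi\leq1$, then
\[
F(x)=\int_0^\infty\phi(u)u^{\gamma-1}e^{-u^2\abs{Px-r}^2/2}\dd u\quad\text{satisfies}\quad\norm[\sigma]F\leq C_{\gamma,d}\,\sigma^{-\gamma/2}.
\]
For $\phi=1$, $F$ is a positive multiple of $\abs{Px-r}^{-\gamma}$.
\end{lemma}

\begin{proof}
Each Gaussian has norm $1$ in $\B$ and norm $(2\pi)^{d/2}u^{-d}$ in $L^1(\R^d)$. Use the first norm for $u\leq\sigma^{-1/2}$ and the second for $u>\sigma^{-1/2}$. The last assertion follows by scaling $u$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:global}]
On its collision subspace, $v(x_i-x_j)$ has $L^1$ norm $2^{-d/2}\norm[L^1]v$. Moreover,
\[
\int_0^\infty\min\bigl\{\norm[\B]v,(2\pi\sigma)^{-d/2}\norm[L^1]v\bigr\}\dd\sigma=\frac d{2\pi(d-2)}\norm[\B]v^{1-2/d}\norm[L^1]v^{2/d}.
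\]
Hence $\kappa_0(V)\leq\kappa$. The function $e^{-\mu\abs r}/\abs r$ has $L^1$ norm $4\pi\mu^{-2}$. It is of the form in Lemma~\ref{lem:power} with $\gamma=1$ and $\phi(u)=\sqrt{2/\pi}\,e^{-\mu^2/2u^2}$. For the screened potential, it follows that $\norm[\sigma]V\leq CQ\min\{\sigma^{-1/2},\mu^{-2}\sigma^{-3/2}\}$, and so $\kappa_0(V)\leq CQ/\mu$. In both cases, apply Theorem~\ref{thm:general} with $\lambda=0$.
\end{proof}

\section{Proof of the time-slicing theorem}\label{sec:slicing}

We return to \eqref{eq:V} and define $W_\tau$ by $e^{-i\tau V}=1-i\tau W_\tau$. This function oscillates infinitely often at each collision, and it contains products of different Coulomb terms. We first show that it is close to $V$ in the collision norms. The time-sliced kernel then becomes a Riemann sum for \eqref{eq:series}. Constants in this section depend on $V$.

\begin{lemma}[One time step]\label{lem:step}
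The function $W_\tau$ has a representation as in Definition~\ref{def:X} with bounded $f_a$. Moreover, $\norm[\sigma]{W_\tau-V}\leq C\tau/\sigma$ for $\sigma\geq\tau^2$.
\end{lemma}

\begin{proof}
Put $h=\sqrt\sigma$, $\delta=\tau/h\leq1$, $\rho_\ell=(P_\ell x-r_\ell)/h$ and $u_\ell=e^{-ic_\ell\delta/\abs{\rho_\ell}}-1$. Expanding $e^{-i\tau V}=\prod_\ell(1+u_\ell)$ gives
\begin{equation}\label{eq:step}
-i\tau(W_\tau-V)=\sum_\ell\Bigl(u_\ell+\frac{ic_\ell\delta}{\abs{\rho_\ell}}\Bigr)+\sum_{\abs S\geq2}\prod_{\ell\in S}u_\ell.
\end{equation}
We show that every term on the right has norm at most $C\delta^2=C\tau^2/\sigma$.

Choose a smooth $\chi$ on $\R^3$ with $0\leq\chi\leq1$, $\chi=1$ for $\abs\rho\leq1/2$, and $\chi=0$ for $\abs\rho\geq1$. The function $\zeta(\rho)=(1-\chi(2\rho))/\abs\rho$ equals $1/\abs\rho$ on the support of $1-\chi$. It belongs to $\B$, since it differs from $\sqrt{2/\pi}\int_0^1e^{-u^2\abs\rho^2/2}\dd u$ by a Schwartz function. Write $u_\ell=b_\ell+f_\ell$ with $f_\ell=\chi(\rho_\ell)u_\ell$. The exponential series in the Banach algebra $\B$ gives
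\[
\norm[\B]{b_\ell}\leq C\delta,\qquad\bigl\|(1-\chi(\rho_\ell))(u_\ell+ic_\ell\delta/\abs{\rho_\ell})\bigr\|_\B\leq C\delta^2.
\]
The bounds $\abs{u_\ell}\leq\min\{2,C\delta/\abs{\rho_\ell}\}$ and $\abs{u_\ell+ic_\ell\delta/\abs{\rho_\ell}}\leq C\delta^2/\abs{\rho_\ell}^2$ give, on $E_\ell$,
\[
\norm[L^1]{f_\ell}\leq C\delta h^3,\qquad\norm[L^2]{f_\ell}^2\leq C\delta^2h^3,\qquad
\bigl\|\chi(\rho_\ell)(u_\ell+ic_\ell\delta/\abs{\rho_\ell})\bigr\|_{L^1}\leq C\delta^2h^3.
\]
This settles the first sum in \eqref{eq:step}.

The second sum consists of terms $\prod_{\ell\in S\setminus T}b_\ell\prod_{\ell\in T}f_\ell$ with $T\subseteq S$. The first product has norm at most $C\delta^{\abs{S\setminus T}}$ in $\B$. Each $E_\ell$ has the form $e_\ell\otimes\R^3$ with $e_\ell\in\R^N$. Choose $T_0\subseteq T$ such that $(e_\ell)_{\ell\in T_0}$ is a basis of the span of $(e_\ell)_{\ell\in T}$, and let $k=\abs{T_0}$. The second product is a bounded function on $E=\sum_{\ell\in T}E_\ell$. This space has dimension $3k$ and the linear coordinates $(P_\ell x)_{\ell\in T_0}$. Bounding the factors outside $T_0$ by $2$, we obtain
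\[
h^{-3k}\Bigl\|\prod_{\ell\in T}f_\ell\Bigr\|_{L^1(E)}\leq C\delta^k.
\]
If $k=1$ and $\abs T\geq2$, the Cauchy--Schwarz inequality improves this to $C\delta^2$. In every case the bound is at most $C\delta^{\min\{\abs T,2\}}$, so the whole term has norm at most $C\delta^2$. Finally, expanding $\prod_\ell(1+b_\ell+f_\ell)-1$ gives the asserted representation of $W_\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slicing}]
For $F\in\X$, define functions of $(x,y)$ by
\[
S_m^n[F]=\tau^m\sum_{\bt\in\Delta_m\cap(\tau\mathbb Z)^m}\Phi_\bt[F,\dots,F](\gamma(\bt)),\qquad
S_m[F]=\int_{\Delta_m}\Phi_\bt[F,\dots,F](\gamma(\bt))\dd\bt.
\]
Expand the factors $1-i\tau W_\tau$ in $U_n(t)$. Proposition~\ref{prop:multi} and Lemma~\ref{lem:step} show that $U_n(t)$ has the bounded continuous kernel
\[
K_n=K_0\Bigl(1+\sum_{m=1}^{n-1}(-i)^mS_m^n[W_\tau]\Bigr).
\]
Let $\tau\leq1$. By Lemmas~\ref{lem:power} and~\ref{lem:step}, for $\sigma\geq\tau$,
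\[
\norm[\sigma]V+\norm[\sigma]{W_\tau}\leq C\sigma^{-1/2},\qquad\norm[\sigma]{W_\tau-V}\leq C\tau^{1/2}\sigma^{-1/2}.
\]
Fix $\lambda$ with $C\sqrt{\pi/\lambda}\leq1/2$. Replacing one argument at a time, and using \eqref{eq:multi} and Lemma~\ref{lem:time}, we obtain
\[
\abs{S_m^n[W_\tau]-S_m^n[V]}\leq m(m+1)2^{-m}e^{\lambda t}\tau^{1/2},\qquad
\abs{S_m^n[V]},\ \abs{S_m[V]}\leq(m+1)2^{-m}e^{\lambda t}.
\]
In view of \eqref{eq:series}, it remains to prove that $S_m^n[V]\to S_m[V]$ uniformly in $(x,y)$ for each fixed $m$.

Let $V_\delta$ arise from \eqref{eq:V} by replacing $\abs r^{-1}$ with the Schwartz function $\sqrt{2/\pi}\int_\delta^{1/\delta}e^{-u^2\abs r^2/2}\dd u$. Lemma~\ref{lem:power} and its proof show that $\norm[\sigma]{V-V_\delta}\leq C\sigma^{-1/2}$ and that $\norm[\sigma]{V-V_\delta}\to0$ as $\delta\downarrow0$. Hence $\kappa_\lambda(V-V_\delta)\to0$. By Lemma~\ref{lem:time}, replacing $V$ with $V_\delta$ changes $S_m^n$ and $S_m$ by an amount that tends to zero uniformly in $n$, $x$ and $y$.

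For fixed $\delta$, $\Phi_\bt[V_\delta,\dots,V_\delta](z)$ is a finite sum of functions $\Psi(\bt,P_{\ell_1}z_1,\dots,P_{\ell_m}z_m)$. The Fourier transform of $\Psi(\bt,\cdot)$ is a fixed Schwartz function times $e^{-i\G_\bt/2}$, so it depends continuously on $\bt\in\overline{\Delta_m}$ in $L^1$. Thus $\Psi\in C_0(\overline{\Delta_m}\times\R^{3m})$. Since $P_{\ell_j}\gamma(t_j)$ is an affine function of $t_j$, Lemma~\ref{lem:riemann} gives $S_m^n[V_\delta]\to S_m[V_\delta]$ uniformly.
\end{proof}

\section{Proofs of the sharpness results}\label{sec:sharp}

The atomic tests use the first Dyson term and the fact that an eigenfunction inherits the regularity of the kernel. The counterexample rests on a different mechanism: a small oscillating potential at a large distance can reflect a fast wave and focus it back on its source.

\begin{proof}[Proof of Proposition~\ref{prop:atoms}]
For (i), formula \eqref{eq:rep} gives
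\[
A_1(t,0,0)=\frac{itZ}{2\pi^2}\int_0^\infty e^{-\lambda}\int_{\R^3}\frac{\dd q}{\abs q^2(\lambda+it\abs q^2/2)}\dd\lambda
=itZ\int_0^\infty\frac{e^{-\lambda}\dd\lambda}{\sqrt{i\lambda t/2}}=Z\sqrt{2\pi it}.
\]
By \eqref{eq:sum}, the terms with $m\geq2$ sum to $O(t)$.

For (ii), let $a_i=\alpha$ for $i\in I$ and $a_i=\beta$ otherwise. We use the following result \cite[Lemma~6.1]{MY}. Suppose that $u=u_0+\abs ru_1$ on an open set meeting $\{r=0\}$, where $u_0,u_1$ are real analytic and $u_1$ does not vanish identically on $\{r=0\}$. Then $w\widehat u\notin L^1$ if $r=x_i-R_\nu$ and $s+a_i\geq1$, or if $r=x_i-x_j$ and $s+a_i+a_j\geq1$. The hydrogen ground state $e^{-\abs x}$ has this form at the nucleus. The positive scalar ground states of helium and lithium have it at every isolated pair collision \cite[proof of Proposition~2.7]{MY}.

Let $\psi$ be the relevant ground state. It decays exponentially \cite{CT}, and it is a constant multiple of $\int K(t,\cdot,y)\psi(y)\dd y$. A polynomial bound would give $\chi\psi\in\B_w$ for every $\chi\in C_c^\infty$, as in the proof of Corollary~\ref{cor:disp}. Since $\theta\geq1$, one of the collisions above meets the condition on the exponents. Taking $\chi=1$ near a point of that collision gives a contradiction.
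\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kato}]
Let $\mathcal F_n$ be the set of real $V\in C_0(\R^D)$ such that
\[
\Bigl|\int f\,e^{-i(H_0+V)}g\Bigr|\leq n\norm[L^1]f\norm[L^1]g\qquad\text{for all }f,g\in C_c^\infty(\{\abs x<1/n\}).
\]
Duhamel's formula shows that $\mathcal F_n$ is closed. By Baire's theorem, it suffices to show that its interior is empty. Suppose instead that it contains a ball about some compactly supported $V_0$.

Let $\widehat\phi$ denote the unitary Fourier transform of $\phi$. Fix a unit vector $e$ and a Schwartz function $\phi$ with $\norm[L^2]\phi=1$ and $\widehat\phi$ supported in the unit ball. For $M\geq4$ and small $\eps>0$, put
\[
g(x)=\eps^{-D/2}\phi(x/\eps)e^{iMe\cdot x/\eps},\qquad u(t)=e^{-it(H_0+V_0)}g,\qquad
J=\int_0^1u(t)u(1-t)\dd t.
\]
Constants $C$ and $C_1$ below are independent of $\eps$ and $M$. The symbols $o(\cdot)$ refer to $\eps\downarrow0$ with $M$ fixed.

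We first bound $J$ from above. Let $W\in C_0$ be real with $\abs W\leq1$, and set $F(\lambda)=\int g\,e^{-i(H_0+V_0+\lambda W)}g$. One has $\norm[L^1]g\leq C\eps^{D/2}$, and the $L^2$ norm of $g$ outside any fixed ball about $0$ decays faster than every power of $\eps$. Hence $\abs{F(\lambda)}\leq C\eps^D$ for $\lambda$ in a fixed interval about $0$. Also $\abs{F''}\leq1$. Taylor's formula at $\lambda=\eps^{D/2}$ gives $\abs{F'(0)}\leq C\eps^{D/2}$. Since $F'(0)=-i\int WJ$ and $W$ is arbitrary,
\begin{equation}\label{eq:upper}
\norm[L^1]J\leq C\eps^{D/2}=o(\eps).
\end{equation}

For a lower bound, introduce the far-field approximation
\[
\tilde u(t,z)=(it)^{-D/2}\eps^{D/2}e^{i\abs z^2/2t}\,\widehat\phi(\eps z/t-Me).
\]
It has norm $1$ in $L^2$ and is supported in $\{\abs{\eps z-tMe}\leq t\}$. The formula for $K_0$ and Plancherel's theorem give
\[
\norm[L^2]{U_0(t)g-\tilde u(t)}=\norm[L^2]{(e^{i\abs x^2/2t}-1)g}\leq C\min\{1,\eps^2/t\}.
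\]
Moreover, $V_0\tilde u(t)=0$ for $t\geq C\eps/M$. Duhamel's formula therefore yields, for $0<t\leq1$,
\begin{equation}\label{eq:far}
\norm[L^2]{u(t)-\tilde u(t)}\leq C\bigl(\eps/M+\eps^2\abs{\log\eps}+\min\{1,\eps^2/t\}\bigr).
\end{equation}
On $\Omega=\{\abs{\eps z-Me/2}\leq1/2\}$, the function $\tilde u(t)$ vanishes unless $\abs{t-1/2}\leq3/(2M)$. Define $\tilde J$ like $J$, with $\tilde u$ in place of $u$. The terms of $J-\tilde J$ that are linear in $u-\tilde u$ involve only these times on $\Omega$, and the quadratic term has $L^1$ norm $O(\eps^2)$ by \eqref{eq:far}. Thus
\[
\norm[L^1(\Omega)]{J-\tilde J}\leq C_1\eps/M^2+o(\eps).
\]

Put $z=\zeta/\eps\in\Omega$. The integral defining $\eps^{-D}\tilde J$ has the phase $\abs\zeta^2/(2\eps^2t(1-t))$. Its amplitude is smooth, independent of $\eps$, and compactly supported in $0<t<1$. The only critical point is $t=1/2$, where the second derivative of the phase is $16\abs\zeta^2/\eps^2$. Stationary phase gives, uniformly on $\Omega$,
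\[
\eps^{-D}\abs{\tilde J(\zeta/\eps)}=\frac{\sqrt{2\pi}\,\eps}{4\abs\zeta}\,2^D\abs{\widehat\phi(2\zeta-Me)}^2+o(\eps).
\]
Since $\abs\zeta\leq M$ there, integration gives $\norm[L^1(\Omega)]{\tilde J}\geq\eps/(2M)+o(\eps)$. For $M\geq4C_1$ we conclude that $\norm[L^1]J\geq\eps/(4M)+o(\eps)$. This contradicts \eqref{eq:upper}.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

The propagator of a many-electron Coulomb Hamiltonian has a bounded continuous kernel, and this kernel is the uniform limit of Feynman's time-sliced integrals. After removal of the quadratic phase, it has the same sharp region of mixed spectral Barron orders as the eigenfunctions. The proofs estimate each interaction in its own collision variable. Proposition~\ref{prop:kato} shows that some such structure is needed beyond the Kato condition.

The amplitude cannot remain bounded as $t\to\infty$ when $H$ has an integrable eigenfunction, since $K$ then does not decay. We do not know whether the factor $e^{Ct}$ can be replaced by a power of $t$. It also remains to determine the rate of convergence in Theorem~\ref{thm:slicing}, and whether $A$ is Lipschitz continuous although it need not belong to $\B^1$ uniformly in $y$.

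\appendix
\section{Approximation lemmas}\label{app}

The first lemma removes the regularization in Sections~\ref{sec:kernel} and~\ref{sec:multi}. The second provides the uniformity in $x$ and $y$ in Section~\ref{sec:slicing}.

\begin{lemma}[Regularization]\label{lem:reg}
Let $V$ be real, with $\abs V\leq\kappa(H_0+\lambda)$ as forms for some $\kappa<1$ and $\lambda>0$. Then $e^{-it(H_0+V*\eta_\eps)}\to e^{-it(H_0+V)}$ strongly as $\eps\downarrow0$.
\end{lemma}

\begin{proof}
Put $R=(H_0+\lambda)^{-1/2}$, $B=RVR$ and $B_\eps=R(V*\eta_\eps)R$. The operator $B_\eps$ is the average, against the probability density $\eta_\eps$, of the conjugates of $B$ by translations. Hence $\norm{B_\eps}\leq\kappa$ and $B_\eps\to B$ strongly. The resolvents $R(1+B_\eps)^{-1}R$ therefore converge strongly to $R(1+B)^{-1}R$. Strong resolvent convergence implies strong convergence of the unitary groups \cite[Theorem~VIII.21]{ReedSimon}.
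\end{proof}

\begin{lemma}[Riemann sums along lines]\label{lem:riemann}
Let $\Psi\in C_0(\overline{\Delta_m}\times\R^{3m})$. For $a_j,v_j\in\R^3$, put $f(\bt)=\Psi(\bt,a_1+t_1v_1,\dots,a_m+t_mv_m)$. As $\tau=t/n\to0$,
\[
\tau^m\sum_{\bt\in\Delta_m\cap(\tau\mathbb Z)^m}f(\bt)\longrightarrow\int_{\Delta_m}f(\bt)\dd\bt
\]
uniformly in all $a_j$ and $v_j$.
\end{lemma}

\begin{proof}
By uniform approximation, assume that $\Psi$ is supported where all spatial variables have length at most $\rho$. Fix $R>0$. The functions $f$ with $\max_j\abs{v_j}\leq R$ are uniformly bounded and equicontinuous, so their Riemann sums converge uniformly. If $\abs{v_j}>R$ for some $j$, then $f$ vanishes unless $t_j$ lies in an interval of length $2\rho/R$. In that case the sum and the integral are both at most $\norm[L^\infty]\Psi\,t^{m-1}(2\rho/R+\tau)$ in modulus. Let first $n\to\infty$ and then $R\to\infty$.
\end{proof}

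\end{document}
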